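\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hh}{\widehat H}
\newcommand{\ind}[1]{\mathbf{1}(#1)}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\title[Ground State Localization in One Dimension]{Localization in the Ground State of Interacting Fermions\\ and Spins in a One-Dimensional Random Potential}
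\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Anderson localization of charge persists at zero temperature for interacting fermion and spin chains in a strong i.i.d.\ potential. The interaction may be any bounded, finite-range interaction that conserves the particle number, and the chemical potential is arbitrary. Almost surely, the one-particle density matrix and all other charged correlations decay exponentially. The ground state energy is exponentially insensitive to a magnetic flux, and the dc conductivity vanishes. The results apply to Anderson--Hubbard chains and ladders and to the Heisenberg chain in a random field, with no assumption on level statistics. The proof carries a relative form bound, uniform in the edge terms, through a multiscale analysis.
\end{abstract}

\maketitle

\section{Introduction}

Free electrons in a one-dimensional random potential are localized \cite{KS}. Their ground state is therefore an insulator, although there is no gap at the Fermi level. The question whether such an insulator survives interactions goes back to Fleishman and Anderson \cite{FA}. Renormalization group arguments predict that it does when the disorder is strong, for fermions and for bosons \cite{GS,FWGF}. To our knowledge there has been no proof for an i.i.d.\ potential, a positive density of particles and a general short-range interaction. This paper gives one.

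Localization is known for a fixed number of interacting particles \cite{AW,CS}, in Hartree--Fock theory \cite{Du}, and for models that are equivalent to free fermions \cite{KP,HSS,SW}. It is known for the random XXZ chain in the Ising phase at bounded energies above the ground state, which in that regime contains no particles \cite{BW,EKS,EK}. The ground state of the Ising model in a random transverse field was treated by means of a positive path integral \cite{CKP}. Imbrie's proof of many-body localization \cite{Im} is conditional on a hypothesis about the spacing of many-body levels. Without such a hypothesis, De Roeck, Giacomin, Harris and Prosniak proved the absence of normal heat conduction in a strongly disordered chain \cite{DGHP}. The result closest to ours is that of Mastropietro \cite{Ma}, who proved exponential decay of the zero-temperature two-point function for weakly interacting spinless fermions in a strong quasi-periodic potential. There, Diophantine conditions keep resonant sites far apart. A random potential has arbitrarily large clusters of resonant sites, and inside them the interaction is not a small perturbation.

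Our starting point is the gap stability theorem of Moon and Nachtergaele \cite{MN}, which builds on \cite{BHM,MZ}. Their argument treats the bulk and the edge of a chain separately. Bulk terms that vanish on local ground states obey a relative form bound, obtained by adding local inequalities over disjoint intervals. Edge terms have bounded total size, because an interval has only two ends. We apply this idea to a system with no gap. Edge terms arise each time we cut the chain, and we place the cuts in rare stretches where the potential expels all particles. The deleted terms are then relatively form bounded, so local inequalities can be added with almost no loss. The spectral flow used in \cite{MN} needs a gap. We replace it by a hierarchical majority vote that defines an almost conserved charge. Only the charge has to be non-resonant, and this is why no information about the spacing of neutral levels is needed.

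Several other ingredients are borrowed. The induction follows the pattern of the multiscale analysis of \cite{FS,vDK}, and hierarchical voting is familiar from \cite{Ga}. Rare regions act as weak links also in \cite{AKPR,DGHP}. Averaging with the concavity of the ground state energy comes from \cite{AWe,AGL}. The appendix contains versions of the IMS formula and of Agmon's estimate \cite{CFKS,Ag}. Dressed charges were used for gapped systems in \cite{BBDF}, and variational bounds that hold for arbitrary boundary terms in \cite{BDDF}. A different stability result without a gap, for symmetry breaking, is given in \cite{YL}. The proofs below are self-contained.

\section{Setting and Main Result}

\subsection{Notations}

An interval $I$ is a finite interval of $\zz$. It has $|I|$ sites, and its interior $I^\circ$ is $I$ without its two end points. We label the bond $\{b,b+1\}$ by $b$, and write $\mathcal B(I)$ for the set of bonds contained in $I$.

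Fix integers $\nu,s\ge1$ and put $p=\nu s$. Each site $x$ carries $\nu$ orbitals, labeled by $i$. For fermions, an orbital consists of $s$ modes $c_{x,i,\sigma}$, and $n_{x,i}=\sum_\sigma c^*_{x,i,\sigma}c_{x,i,\sigma}$. For spins, an orbital is a spin of magnitude $s/2$, and $n_{x,i}=S^3_{x,i}+s/2$. In both cases
\[
n_x=\sum_{i=1}^\nu n_{x,i}\in\{0,\dots,p\},\qquad N_X=\sum_{x\in X}n_x .
\]
The algebra of observables of a finite set $X$ is $\A_X$. An observable $A\in\A_X$ has \emph{charge} $k$ if $[N_X,A]=kA$. A fermion observable is \emph{even} if it commutes with the parity, and all spin observables count as even. Even observables with disjoint supports act on different tensor factors.

For a Hamiltonian $H$ of a finite system, $E(H)$ is its lowest eigenvalue and
\[
\Hh=H-E(H)\ge0 .
\]
A \emph{ground state} is any state $\omega$ with $\omega(\Hh)=0$. It need not be pure or unique. The letters $C$ and $m$ denote positive constants that depend only on $\nu$ and $s$, and ``$\ell$ large'' means that $\ell$ exceeds such a constant.

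\subsection{Assumptions}

The Hamiltonian of an interval $I$ is
\begin{equation}\label{eq:H}
H_I=\sum_{x\in I}\sum_{i=1}^\nu h_{x,i}\,n_{x,i}+\sum_{b\in\mathcal B(I)}\Phi_b .
\end{equation}
We make three assumptions.
\begin{enumerate}
\item \textbf{Bounded interaction}: $\Phi_b=\Phi_b^*\in\A_{\{b,b+1\}}$ is non-random and $\norm{\Phi_b}\le1$.
\item \textbf{Conservation of charge}: $[\Phi_b,n_b+n_{b+1}]=0$.
\item \textbf{Strong disorder}: the $h_{x,i}$ are i.i.d., with a density bounded by $1/\lambda$, and $\lambda\ge\lambda_0$.
\end{enumerate}
The constant $\lambda_0$ depends only on $\nu$ and $s$, and is fixed in Proposition \ref{prop:msa}. The terms $\Phi_b$ contain both the hopping and the interaction, and need not be translation invariant. Interactions of finite range are included by grouping sites. Assumption (3) is unchanged when a constant is added to the potential, so the chemical potential is arbitrary.

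\subsection{Edge terms}

Our estimates on an interval will not depend on what is attached to its ends.

\begin{definition}
An \emph{extension} of $H_I$ is a Hamiltonian $H=H_I+K$ on a finite set $\La\supset I$, where $K$ is any even self-adjoint element of $\A_{\La\setminus I^\circ}$.
\end{definition}

The term $K$ need not be small, short-ranged or charge conserving. If $J\subset I$, then an extension of $H_I$ is also an extension of $H_J$.

\subsection{The main result}

Let $r\ge1$ be an integer, let $J$ be an interval with $|J|\le r$, and let $I$ be obtained by adding $r$ sites on each side of $J$. For an extension $H$ of $H_I$, define
\[
\mathcal C(H)=\sup|\omega(AB)| .
\]
The supremum is over all ground states $\omega$ of $H$, all $A\in\A_J$ of non-zero charge and all $B\in\A_{\La\setminus I}$, with $\norm A,\norm B\le1$.

\begin{theorem}[Decay of charged correlations]\label{thm:corr}
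Under assumptions (1)--(3) the following hold.
\begin{enumerate}
\item[(i)] There is an event of probability at least $1-Cr^{-4}$, depending only on the potential in $I$, on which $\mathcal C(H)\le Ce^{-mr}$ for every extension $H$ of $H_I$.
\item[(ii)] If $K$ is independent of the potential in $I$, then $\ee\,\mathcal C(H_I+K)\le Ce^{-m\sqrt r}$.
\end{enumerate}
\end{theorem}

Call a state of the infinite chain a \emph{limit ground state} if it is a weak-$*$ limit point, as $L\to\infty$, of ground states of extensions of $H_{[-L,L]}$. Part (i) and the Borel--Cantelli lemma give the following consequence.

\begin{corollary}\label{cor:as}
Almost surely, for each $x$ there is $C_x<\infty$ such that every limit ground state $\omega$ satisfies
\[
|\omega(AB)|\le C_x\,e^{-m|x-y|}\norm A\norm B
\]
for all $y\ne x$, all $A\in\A_{\{x\}}$ of non-zero charge and all $B\in\A_{\{y\}}$.
\end{corollary}

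For fermions this applies to the one-particle density matrix and to pair correlations. The next theorem verifies Kohn's criterion for an insulator \cite{Ko}. Let $K$ be an even self-adjoint element of $\A_{\{1,L\}}$ that closes $[1,L]$ into a ring. A flux $\phi$ through the ring replaces $K$ by $K_\phi=e^{i\phi n_1}Ke^{-i\phi n_1}$.

\begin{theorem}[Insensitivity to a flux]\label{thm:flux}
Under assumptions (1)--(3), with probability at least $1-CL^{-4}$,
\[
\big|E(H_{[1,L]}+K_\phi)-E(H_{[1,L]}+K)\big|\le Ce^{-mL}\qquad\text{for all $K$ and $\phi$.}
\]
\end{theorem}

Finally, let $\La$ be an interval, let $P_\xi$ be the spectral projection of $\Hh_\La$ for the eigenvalue $\xi$, and let $\omega_\La$ be the state with density matrix proportional to $P_0$. With the polarization $X=\sum_{x\in\La}x\,n_x$, Kubo's formula gives the conductivity measure
\[
\Sigma_\La=\frac{\pi}{|\La|}\,\ee\sum_{\xi>0}\xi\,\omega_\La(XP_\xi X)\,\delta_\xi .
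\]

\begin{theorem}[Charge fluctuations and conductivity]\label{thm:cond}
Under assumptions (1)--(3), in the state $\omega_\La$, for all $x,y\in\La$ and all intervals $J\subset\La$,
\[
\ee\,|\Cov(n_x,n_y)|\le\frac{C}{(1+|x-y|)^{6}},\qquad \ee\Var(N_J)\le C,\qquad \ee\Var(X)\le C|\La| .
\]
Every vague limit point $\Sigma$ of the measures $\Sigma_\La$ on $[0,\infty)$ has zero dc conductivity:
\[
\lim_{\xi\downarrow0}\ \xi^{-1}\,\Sigma([0,\xi])=0 .
\]
\end{theorem}

The bound on $\Var(X)$ says that the localization length of \cite{RS,SWM} is finite. The theorems concern ground states at a fixed chemical potential. We make no claim about highly excited states, weak disorder or higher dimensions. The restriction to charged observables in Theorem \ref{thm:corr} cannot be dropped, as we show in Section \ref{sec:examples}.

\section{Stability of localization in the charge sector}\label{sec:main}

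We start with two normalizations. Put $z=e^{1152\nu}$ and $\Gamma=4+4z$, and assume $\lambda\ge8\Gamma$. Then $|h_{x,i}|<\Gamma$ has probability at most $1/4$. After a particle-hole transformation, if necessary,
\begin{equation}\label{eq:sign}
\mathbb P(h_{x,i}\ge\Gamma)\ge3/8 .
\end{equation}
Next, the empty state of two neighboring sites is an eigenvector of $\Phi_b$, by assumption (2). We subtract its eigenvalue, which does not change any $\Hh$. From now on
\begin{equation}\label{eq:vac}
\norm{\Phi_b}\le2,\qquad \pm\Phi_b\le2(n_b+n_{b+1}).
\end{equation}

\subsection{Cutting the chain}

For $w\ge2$, a \emph{$w$-barrier} is an interval of $3w$ sites on which all $h_{x,i}\ge\Gamma$. Its \emph{core} consists of the middle $w$ sites. On the length scale $\ell$ we use
\begin{equation}\label{eq:w}
w(\ell)=\Big\lfloor\frac{\log\ell}{24\nu}\Big\rfloor,\qquad\text{so that}\quad z^{-w(\ell)}\le\ell^{-24}\quad\text{for large }\ell .
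\end{equation}
By \eqref{eq:sign}, a given interval of $3w(\ell)$ sites is a barrier with probability at least $\ell^{-1/8}$. Disjoint intervals are independent. Hence, for large $\ell$ and any interval $J$ with $|J|\ge\lfloor\ell^{1/4}\rfloor$,
\begin{equation}\label{eq:nobarrier}
\mathbb P\big(J\text{ contains no $w(\ell)$-barrier}\big)\le\exp(-\ell^{1/10}).
\end{equation}

\begin{lemma}\label{lem:cut}
Suppose $I$ contains disjoint $w$-barriers with cores $S_0,\dots,S_M$, ordered from left to right, and put $\eta=p|I|z^{-w}$. For $1\le t\le w-1$ and $1\le j\le M$, let $\La_j(t)$ be the interval of sites between the $t$-th bond of $S_{j-1}$ and the $t$-th bond of $S_j$. Then every extension $H$ of $H_I$ satisfies
\begin{gather}
\sum_{j=1}^M\Hh_{\La_j(t)}\le3\Hh+4\eta\qquad\text{for each }t,\label{eq:cut1}\\
\frac1{w-1}\sum_{t=1}^{w-1}\sum_{j=1}^M\Hh_{\La_j(t)}\le\Big(1+\frac4{w-1}\Big)\Hh+6\eta .\label{eq:cut2}
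\end{gather}
\end{lemma}

\begin{proof}
For $0\le d\le w$, let $T_d$ be the union of the cores, each enlarged by $d$ sites on both sides. We first show that
\begin{equation}\label{eq:empty}
N_{T_0}\le\Hh+\eta .
\end{equation}
Let $d<w$ and $T=T_d$, so that $T\subset I^\circ$. Let $P$ project onto $N_T=0$. For an even operator $O$, define the even operator $O^T$, supported outside $T$, by $POP=O^TP$. The map $O\mapsto O^T$ preserves order and fixes operators supported outside $T$. In particular $H^T\ge E(H)$, so $\Hh\ge H-H^T$.

Only the terms that touch $T$ contribute to $H-H^T$. The potential contributes at least $\Gamma N_T$. By \eqref{eq:vac}, a bond inside $T$ contributes at least $-2(n_b+n_{b+1})$, and a bond joining $x\in T$ to $y\notin T$ contributes at least $-2n_x-4n_y$. Therefore
\[
\Hh\ge(\Gamma-4)N_{T_d}-4N_{T_{d+1}},\qquad\text{that is,}\qquad N_{T_d}\le\frac{\Hh}{4z}+\frac{N_{T_{d+1}}}{z}.
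\]
Iterating, and using $N_{T_w}\le p|I|$, gives \eqref{eq:empty}.

Now let $W_t$ be the sum of the terms $\Phi_b$ on the $t$-th bonds of the cores, and put $H^t=H-W_t$. By \eqref{eq:vac},
\begin{equation}\label{eq:Wt}
\pm W_t\le2N_{T_0},\qquad \pm\sum_{t=1}^{w-1}W_t\le4N_{T_0}.
\end{equation}
The proof of \eqref{eq:empty} applies to $H^t$ as well. So a ground state of $H^t$ gives $N_{T_0}$ an expectation of at most $\eta$. Using it as a trial state for $H$, we find $E(H)\le E(H^t)+2\eta$.

The Hamiltonian $H^t$ is a sum of even operators with disjoint supports, namely the $H_{\La_j(t)}$ and one remaining term. Hence
\[
\sum_j\Hh_{\La_j(t)}\le H^t-E(H^t)\le\Hh-W_t+2\eta .
\]
Both claims now follow from \eqref{eq:Wt} and \eqref{eq:empty}.
\end{proof}

We need the average over $t$ because the cuts will be repeated on infinitely many scales. The factors in \eqref{eq:cut2} will have a finite product.

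\subsection{Rigidity of the density}

For $\delta\ge0$ define
\[
\osc_x(H,\delta)=\sup\big\{|\omega(n_x)-\omega'(n_x)|:\ \omega(\Hh)\le\delta,\ \omega'(\Hh)\le\delta\big\},
\]
where $\omega$ and $\omega'$ range over states. Lemma \ref{lem:wegner} in the Appendix shows that the mean of this quantity is at most $3p\sqrt\delta$.

\begin{definition}
A Hamiltonian $H$ is \emph{$\delta$-rigid on $J$}, with reference densities $(\bar n_x)_{x\in J}$, if
\[
\sum_{x\in J}|\omega(n_x)-\bar n_x|\le\frac18\qquad\text{for every state $\omega$ with }\omega(\Hh)\le\delta .
\]
An interval $I$ is \emph{$\delta$-regular} if $\sum_{x\in J}\osc_x(H_J,4\delta)\le1/8$ for every subinterval $J$ of $I$.
\end{definition}

\begin{lemma}\label{lem:rigid}
An interval $I$ is $\delta$-regular with probability at least $1-C|I|^3\sqrt\delta$. Suppose that $I$ is $\delta$-regular and contains two disjoint $w$-barriers, and that $4p|I|z^{-w}\le\delta$. Then all extensions of $H_I$ are $\delta$-rigid on the sites between the barriers, with the same reference densities.
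\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{lem:wegner}, Markov's inequality and a union bound over $J$. For the second, let $J=\La_1(1)$ in Lemma \ref{lem:cut}, and let $\bar n_x$ be the densities in a ground state of $H_J$. If $\omega(\Hh)\le\delta$, then $\omega(\Hh_J)\le4\delta$ by \eqref{eq:cut1}. So $|\omega(n_x)-\bar n_x|\le\osc_x(H_J,4\delta)$ for $x\in J$.
\end{proof}

\subsection{Almost conserved charges}\label{sec:gates}

A \emph{profile} on $I$ is an element $q=(q_b)$ of $\zz^{\mathcal B(I)}$. One should think of $q_b$ as the charge to the left of the bond $b$. We write $q+1$ for the profile with all entries raised by one, and $q^{b,k}$ for the profile with only $q_b$ raised by $k$. A function $f$ of the profile is \emph{invariant} if $f(q+1)=f(q)$, and \emph{covariant} if $f(q+1)=f(q)+1$.

An invariant function depends only on the differences $q_x-q_{x-1}$, $x\in I^\circ$. We identify it with the observable obtained by substituting $n_x$ for $q_x-q_{x-1}$. This observable commutes with the potential and with every edge term $K$. A function of the profile on $I$ is also regarded as a function of the profile on any larger interval.

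A bond $b$ is \emph{pivotal} for $f$ at $q$ if $f(q^{b,k})\ne f(q)$ for some $|k|\le p$. Let $\Piv(f)(q)$ be the number of pivotal bonds. If $f$ is invariant or covariant, then $\Piv(f)$ is invariant, and so it is an observable.

\begin{definition}\label{def:gate}
Let $|I|=\ell$ and $0\le\tau\le1/20$. A \emph{$\tau$-gate} on $I$ is a covariant real function $G$ of the profile with the following properties.
\begin{enumerate}
\item[(G1)] $|G(q)-G(q')|\le e^\tau\ell^{-1}\sum_b|q_b-q'_b|$ for all $q,q'$.
\item[(G2)] There are a probability vector $(\pi_b)$ and $g\in\rr$ with $|G(q)-\sum_b\pi_bq_b-g|\le\tau$ for all $q$.
\item[(G3)] For every extension $H$ of $H_I$,
\[
\Piv(G)+\ell^{-20}\,\ind{G\notin\zz}\le e^\tau\Hh+\ell^{-40}.
\]
\end{enumerate}
A \emph{gate} is a $\tau$-gate for some $\tau\le1/20$.
\end{definition}

Thus $G$ measures the charge to the left of $I$, and by (G1) it takes of the order of $\ell$ hops to change it by one unit. The relative form bound (G3) says that at low energy $G$ is an integer which no single hop can change. We write $[G]=\lfloor G+1/2\rfloor$. This function is covariant, and $\Piv([G])\le\Piv(G)$. Put $\kappa_0=(640p^3)^{-1/2}$.

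\begin{lemma}\label{lem:leak}
Let $G$ be a gate on $I$, with $\ell=|I|$ large. Every ground state $\omega$ of an extension of $H_I$ satisfies
\[
\omega\big(\Piv([G])\big)\le e^{-\kappa_0\ell/4}.
\]
\end{lemma}

\begin{proof}
Let $\theta=e^{-\tau}\ell$, $u=\theta\dist(G,\zz)$ and $V=\Piv(G)+\frac12\ell^{-20}$. By (G3), the projection $\Pi=\ind{u>0}$ satisfies $\Pi V\Pi\le2\,\Pi\Hh\Pi$. Lemma \ref{lem:agmon}, with $a=2$, $\kappa=\kappa_0$ and $R=\ell/4$, gives
\[
\tfrac12\ell^{-20}\,\omega\big(\ind{u\ge\ell/4}\big)\le4\ell e^{-\kappa_0\ell/2}.
\]
If some bond is pivotal for $[G]$ at $q$, then $G(q)$ is within $p/\theta$ of a half-integer, so $u(q)\ge\theta/2-p\ge\ell/4$. Hence $\omega(\Piv([G]))\le8\ell^{22}e^{-\kappa_0\ell/2}$, and the claim follows for large $\ell$.
\end{proof}

Let $G_1,G_2$ be gates on disjoint intervals $I_1,I_2$, with $I_1$ to the left of $I_2$. The function $Q=[G_2]-[G_1]$ is invariant and integer-valued. By covariance, as an observable it has the form
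\begin{equation}\label{eq:Q}
Q=N_{J'}+f_1+f_2 ,
\end{equation}
where $J'$ runs from the last site of $I_1$ to the first site of $I_2$, and $f_j$ is a function of the $n_x$ with $x\in I_j^\circ$. It is a dressed version of the charge between the two gates.

\begin{lemma}\label{lem:pin}
Suppose $|I_1|=|I_2|=\ell\ge60$ and $0<\delta\le\ell^{-21}$. Let $J$ be the smallest interval containing $I_1\cup I_2$, and fix numbers $(\bar n_x)_{x\in J}$. There is an integer $k$ such that
\begin{equation}\label{eq:pin}
\delta\,\ind{Q\ne k}\le\Hh+4p\big(\Piv([G_1])+\Piv([G_2])\big)
\end{equation}
for every extension $H$ of $H_J$ that is $\delta$-rigid on $J$ with reference densities $\bar n$.
\end{lemma}

\begin{proof}
Let $F$ be the difference of the affine functions that approximate $G_2$ and $G_1$ in (G2). Then
\[
F=\sum_{x\in J}\beta_xn_x+\text{const},\qquad 0\le\beta_x\le1 .
\]
Let $\bar F$ be its value at $\bar n$, and let $k$ be an integer nearest to $\bar F$.

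Put $P_j=\ind{Q=j}$. Suppose that the range of $P_j$ contains a unit vector whose state $\omega$ has $\omega(\Hh)\le\delta$. By (G3),
\[
\omega\big(\ind{G_i\notin\zz}\big)\le\ell^{20}(2\delta+\ell^{-40})\le1/20\qquad(i=1,2).
\]
Since $|G_i-[G_i]|\le\frac12\ind{G_i\notin\zz}$, property (G2) gives $|\omega(F)-j|\le3/20$. Rigidity gives $|\omega(F)-\bar F|\le1/8$. So $|j-\bar F|<1/2$, and $j=k$. We conclude that $P_j\Hh P_j\ge\delta P_j$ for all $j\ne k$.

By Lemma \ref{lem:ims}, $\sum_jP_j\Hh P_j\le\Hh+\sum_j|\nabla P_j|^2$. Each change $q\to q^{b,k'}$ that alters $Q$ contributes $2$ to the last sum, which is therefore at most $4p\Piv(Q)$. Finally $\Piv(Q)\le\Piv([G_1])+\Piv([G_2])$.
\end{proof}

\subsection{Relative form boundedness on all scales}

We now show that gates exist.

\begin{proposition}\label{prop:msa}
There are $\ell_0$ and $\lambda_0$, depending only on $\nu$ and $s$, such that the following holds for $\lambda\ge\lambda_0$. For each interval $I$ with $|I|=\ell\ge\ell_0$ there is an event, ``$I$ is good'', that depends only on the potential in $I$ and has probability at least $1-\ell^{-4}$. A good interval carries a gate.
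\end{proposition}

\begin{proof}
We show by induction that a good interval of length $\ell$ carries a $\tau(\ell)$-gate, where
\[
\tau(\ell)=\frac{C_1}{\log\ell}\quad(\ell_0\le\ell<\ell_0^2),\qquad
\tau(\ell)=\tau\big(\lfloor\sqrt\ell\rfloor\big)+\frac{C_1}{\log\ell}\quad(\ell\ge\ell_0^2).
\]
Then $\tau(\ell)\le2C_1/\log\ell_0$. The constant $C_1\ge1$ comes from Steps 3--5 and depends only on $\nu$ and $s$. We choose $\ell_0$ next, so large that $2C_1/\log\ell_0\le1/20$ and that all estimates stated for large $\ell$ hold for $\ell\ge\ell_0$. We choose $\lambda_0$ last.

Put $\ep=\ell^{-1/4}$. Let $\rho:\rr\to\rr$ be the continuous function that equals $j$ on $[j-\ep,j+\ep]$ for each integer $j$ and is affine in between. It satisfies
\begin{equation}\label{eq:rho}
\rho(t+1)=\rho(t)+1,\qquad|\rho(t)-t|\le\ep,\qquad|\rho(t)-\rho(t')|\le\frac{|t-t'|}{1-2\ep}.
\end{equation}

\smallskip
\emph{Step 1: the initial scales.} Let $\ell_0\le\ell<\ell_0^2$ and $\Gamma_0=4\ell_0^{84}$. Call $I$ good if $|h_{x,i}|\ge\Gamma_0$ for all $x\in I$ and all $i$. The probability that this fails is at most $2\nu\ell\Gamma_0/\lambda$. This is at most $\ell^{-4}$ if we take $\lambda_0=\max\{8\Gamma,\,2\nu\Gamma_0\ell_0^{10}\}$.

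Let $n^*_x=s\,\#\{i:h_{x,i}<0\}$, and choose a profile $q^*$ with $q^*_x-q^*_{x-1}=n^*_x$ on $I^\circ$. Set
\[
G(q)=\rho\Big(\frac1{\ell-1}\sum_{b\in\mathcal B(I)}(q_b-q^*_b)\Big).
\]
By \eqref{eq:rho}, $G$ is covariant and satisfies (G1) and (G2) with $\tau=1/\log\ell$. Let $\Pi$ project onto the configurations with $n_x\ne n_x^*$ for some $x\in I^\circ$. On all other configurations the argument of $\rho$ is an integer, and no bond is pivotal because $p/(\ell-1)\le\ep$. So the left side of (G3) is at most $\ell\,\Pi$.

Let $H$ be an extension of $H_I$, and let $H^0$ be obtained by deleting all $\Phi_b$ with $b\in\mathcal B(I)$. In $H^0$ the sites of $I^\circ$ are decoupled, so $H^0-E(H^0)\ge\Gamma_0\Pi$. Since $\norm{H-H^0}\le2\ell$, we get $\Gamma_0\Pi\le\Hh+4\ell$. As $\Gamma_0\ge4\ell^{42}$, this gives $\ell\,\Pi\le\Hh+\ell^{-40}$, and (G3) holds.

\smallskip
\emph{Step 2: good intervals on larger scales.} Let $\ell\ge\ell_0^2$, and put
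\[
\ell'=\lfloor\ell^{1/2}\rfloor,\quad \ell''=\lfloor\ell^{1/4}\rfloor,\quad M=\Big\lfloor\frac{\ell-\ell''}{\ell'+\ell''}\Big\rfloor,\quad w=w(\ell),\quad\delta=\ell^{-16}.
\]
Place in $I$, alternately, $M+1$ \emph{buffers} of length $\ell''$ and $M$ \emph{blocks} of length $\ell'$. Then $M\le2\ell^{1/2}$ and $(M-3)\ell'\ge(1-C\ep)\ell$. Call $I$ good if
\begin{enumerate}
\item[(a)] every buffer contains a $w$-barrier,
\item[(b)] $I$ is $\delta$-regular, and
\item[(c)] at most three blocks fail to be good.
\end{enumerate}
The blocks are independent. By \eqref{eq:nobarrier}, Lemma \ref{lem:rigid} and the induction hypothesis, $I$ fails to be good with probability at most
\[
\ell\exp(-\ell^{1/10})+C\ell^{-5}+M^4(\ell')^{-16}\le\ell^{-4}.
\]

\smallskip
\emph{Step 3: the vote.} Suppose that $I$ is good. Choose a barrier in each buffer. By \eqref{eq:w}, $\eta=p\ell z^{-w}\le p\ell^{-23}$. Choose also $M'=M-3$ good blocks, with $\tau'$-gates $G_1,\dots,G_{M'}$ ordered from left to right, where $\tau'=\tau(\ell')$.

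By Lemma \ref{lem:rigid}, all extensions of $H_I$ are $\delta$-rigid between the first and the last barrier, with the same reference densities. Since $\delta\le(\ell')^{-21}$, Lemma \ref{lem:pin} applies to each pair $G_1,G_j$ with $j\ge2$. It provides an integer $k_j$ that does not depend on the extension. With $k_1=0$, define
\[
\bar G=\frac1{M'}\sum_{j=1}^{M'}(G_j-k_j),\qquad G=\rho(\bar G),\qquad \theta=M'e^{-\tau'}\ell'.
\]
The blocks have no bonds in common, so $\bar G$ has Lipschitz constant $1/\theta$ in the sense of (G1). By \eqref{eq:rho}, $G$ is covariant and satisfies (G1) and (G2) with $\tau=\tau'+C\ep$.

To prove (G3), fix an extension $H$ of $H_I$ and put
\[
u=\theta\dist(\bar G,\zz),\qquad \Pi=\ind{u>0},\qquad V=\ell^{-20}+\sum_{j}\Piv(G_j),\qquad R=\ep\theta-p .
\]
We have $R\ge\frac12\ell^{3/4}$. If $u(q)<R$, then $\bar G(q)$ and all $\bar G(q^{b,k})$ with $|k|\le p$ lie in one interval on which $\rho$ is constant. Moreover, a bond that is pivotal for $G$ or for $u$ is pivotal for some $G_j$. Hence $\Piv(u)\le V$, and
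\begin{equation}\label{eq:reduce}
\Piv(G)+\ell^{-20}\ind{G\notin\zz}\le V\,\ind{u\ge R}.
\end{equation}

\smallskip
\emph{Step 4: adding the form bounds.} In Lemma \ref{lem:cut}, each block lies in its own interval $\La_i(t)$, and $H_{\La_i(t)}$ is an extension of the Hamiltonian of that block. Apply (G3) for each $G_j$ to this extension, sum over $j$ and average over $t$. By \eqref{eq:cut2},
\[
\sum_j\Piv(G_j)\le e^{\tau'}\Big(1+\frac4{w-1}\Big)\Hh+12\eta+M(\ell')^{-40}.
\]
Consequently
\begin{equation}\label{eq:V}
V\le e^{\tau'}\Big(1+\frac4{w-1}\Big)\Hh+\ell^{-19}.
\end{equation}

\smallskip
\emph{Step 5: improving the error term.} If all $G_j$ are integers and $G_j-G_1=k_j$ for all $j$, then $\bar G$ is an integer. So
\[
\Pi\le\sum_j\ind{G_j\notin\zz}+\sum_{j\ge2}\ind{[G_j]-[G_1]\ne k_j}.
\]
We bound the first sum by (G3), and the second by \eqref{eq:pin} and (G3), all applied to $H$ itself. Since $(\ell')^{20}\le\delta^{-1}$, this gives
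\[
\Pi\le CM\delta^{-1}\big(\Hh+(\ell')^{-40}\big)\le C\ell^{33/2}\Hh+\tfrac12 .
\]
Multiplying by $\Pi$ on both sides, we find $\Pi\le\ell^{17}\,\Pi\Hh\Pi$. Thus, on the range of $\Pi$, the constant in \eqref{eq:V} is negligible compared with the energy:
\[
\Pi V\Pi\le a\,\Pi\Hh\Pi,\qquad a=e^{\tau'}\Big(1+\frac4{w-1}\Big)+\ell^{-2}\le4 .
\]
Apply Lemma \ref{lem:agmon} with $\kappa=\ell^{-1/4}$. As $\norm V\le\ell$ and $2\kappa R\ge\ell^{1/2}$, we obtain
\[
V\,\ind{u\ge R}\le a\,(1+C\ell^{-1/2})\,\Hh+4\ell\exp(-\ell^{1/2})\le e^{\tau'+C/\log\ell}\,\Hh+\ell^{-40}.
\]
Together with \eqref{eq:reduce} this proves (G3). So $G$ is a $(\tau'+C_1/\log\ell)$-gate, and the induction is complete.
\end{proof}

\section{Correlations and transport in the ground state}

In the proofs below we may assume that $r$, $L$ and $|x-y|$ are large. The remaining cases are covered by increasing $C$.

\subsection{Charged correlations}

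\begin{proof}[Proof of Theorem \ref{thm:corr}]
Suppose that $I$ contains good intervals of length $\ell$, one on each side of $J$ and disjoint from it. Let $G_1,G_2$ be their gates, and put $Q=[G_2]-[G_1]$. Suppose also that $H$ is $\delta$-rigid on the smallest interval containing both, for some $\delta\le\ell^{-21}$. By Lemmas \ref{lem:pin} and \ref{lem:leak}, there is a projection $P=\ind{Q=k}$ such that
\[
\omega(\mathbf 1-P)\le8p\,\delta^{-1}e^{-\kappa_0\ell/4}
\]
for all ground states $\omega$. By \eqref{eq:Q}, an observable $A\in\A_J$ of non-zero charge shifts $Q$ by that charge, while $B\in\A_{\La\setminus I}$ commutes with $Q$. Hence $PABP=0$, and so
\[
AB=(\mathbf 1-P)AB+PAB(\mathbf 1-P).
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CH}
\mathcal C(H)\le C\,\delta^{-1/2}e^{-\kappa_0\ell/8}.
\end{equation}

For (i), take $\ell=\lfloor r/2\rfloor$ and $\delta=\ell^{-22}$. Consider the event that the two intervals of length $\ell$ adjacent to $J$ are good, that each of the two remaining parts of $I$ contains a $w(\ell)$-barrier, and that $I$ is $\delta$-regular. By Proposition \ref{prop:msa}, \eqref{eq:nobarrier} and Lemma \ref{lem:rigid}, it has probability at least $1-Cr^{-4}$. Since $|I|\le7\ell$, the bound \eqref{eq:w} gives $4p|I|z^{-w(\ell)}\le\delta$. So on this event every extension has the required rigidity, by Lemma \ref{lem:rigid}, and \eqref{eq:CH} proves (i).

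For (ii), take $\ell=\lfloor\sqrt r\rfloor$ and $\delta=e^{-\kappa_0\ell/8}$. On each side of $J$, the interval $I$ contains $\ell$ disjoint intervals of length $\ell$. With probability at least $1-2\ell^{-4\ell}$, there is a good one on both sides. Lemma \ref{lem:wegner}, applied to $H$ itself, shows that $\sum_{x\in I}\osc_x(H,\delta)\le1/8$ with probability at least $1-Cr\sqrt\delta$. In that case $H$ is $\delta$-rigid on $I$, with the densities of any ground state as reference. Since $\mathcal C(H)\le1$ always, \eqref{eq:CH} gives
\[
\ee\,\mathcal C(H)\le Ce^{-\kappa_0\ell/16}+2\ell^{-4\ell}+Cre^{-\kappa_0\ell/16},
\]
which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:as}]
Take $J=\{x\}$. Almost surely, the event in Theorem \ref{thm:corr}(i) occurs for all but finitely many $r$. The bound on this event is uniform in the extension, so it passes to weak-$*$ limits. Apply it with $r=|x-y|-1$.
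\end{proof}

\subsection{Magnetic flux}

\begin{proof}[Proof of Theorem \ref{thm:flux}]
With probability at least $1-L^{-4}$, the interval $I=[1,L]$ carries a gate $G$. We use it to remove the flux by a gauge transformation. Evaluate $[G]$ at the profile $q_b=N_{[1,b]}$. By covariance, the resulting observable is $n_1$ plus a function of the $n_x$ with $x\in I^\circ$. So $U=e^{i\phi[G]}$ satisfies $UKU^*=K_\phi$, and it commutes with the potential. With the components $\Phi_b^k$ defined in Section \ref{sec:agmon},
\[
U(H_I+K)U^*-(H_I+K_\phi)=\sum_{b,k}\Phi_b^k\big(e^{i\phi\nabla_{b,k}[G]}-1\big).
\]
Let $\chi_{b,k}=\ind{\nabla_{b,k}[G]\ne0}$. Then $\Phi_b^k\chi_{b,k}=\chi_{b,-k}\Phi_b^k$. So the expectation of the right side in a vector $v$ is at most
\[
\sum_{b,k}4\norm{\chi_{b,-k}v}\,\norm{\chi_{b,k}v}\le8p\,\langle v,\Piv([G])v\rangle .
\]
Let $v$ be a normalized ground state vector of $H_I+K_\phi$, which is an extension of $H_I$. Lemma \ref{lem:leak} gives
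\[
E(H_I+K)\le E(H_I+K_\phi)+8p\,e^{-\kappa_0L/4}.
\]
Replacing $K$ by $K_\phi$ and $\phi$ by $-\phi$ gives the opposite inequality.
\end{proof}

\subsection{Density correlations and conductivity}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Let $x<y$, $\ell=y-x-1$ and $I=[x-\ell,x+\ell]$. We may assume $I\subset\La$. If not, we add sites with independent potentials and with $\Phi_b=0$ on the new bonds, which does not change the state on $\La$. Write $\omega=\omega_\La$, and put $\delta=\ell^{-16}$ and $\eta=p|I|z^{-w(\ell)}\le3p\ell^{-23}$.

By \eqref{eq:nobarrier}, except with probability $2\exp(-\ell^{1/10})$, the interval $I$ contains a $w(\ell)$-barrier on each side of $x$. Then \eqref{eq:cut1} provides an interval $J\subset I$ containing $x$, with $\omega(\Hh_J)\le4\eta$.

Let $P$ be a spectral projection of $n_y$. It commutes with $n_x$ and with $H_J$. If $\omega(P)<4\eta/\delta$, then $|\Cov(n_x,P)|\le4p\eta/\delta$. Otherwise, both $\omega$ and the conditioned state $\omega(P\cdot P)/\omega(P)$ give $\Hh_J$ an expectation of at most $\delta$, and so $|\Cov(n_x,P)|\le\osc_x(H_J,\delta)$. Summing over the spectral projections of $n_y$, we get
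\[
|\Cov(n_x,n_y)|\le C\ell^{-7}+C\sum_{J:\ x\in J\subset I}\osc_x(H_J,\delta).
\]
By Lemma \ref{lem:wegner}, the right side has mean at most $C\ell^{-6}$. This is the first claim.

Lemma \ref{lem:wegner} with $\delta=0$ shows that, almost surely, all ground states of $H_\La$ have the same expectation of $N_\La$. Since $N_\La$ is conserved, it then has a definite value in $\omega$. Hence $\sum_y\Cov(n_x,n_y)=0$ for each $x$, and
\[
\Var(N_J)=-\sum_{x\in J,\,y\notin J}\Cov(n_x,n_y),\qquad
\Var(X)=-\frac12\sum_{x,y}(x-y)^2\Cov(n_x,n_y).
\]
The two variance bounds follow from the first claim.

Finally,
\[
\int\xi^{-1}\,\Sigma_\La(d\xi)=\frac\pi{|\La|}\,\ee\,\omega\big(X(\mathbf 1-P_0)X\big)\le\frac\pi{|\La|}\,\ee\Var(X)\le C .
\]
In particular $\Sigma_\La([0,\xi))\le C\xi$, so a vague limit point $\Sigma$ has no atom at $0$. By lower semicontinuity, $\int_{(0,\infty)}\xi^{-1}\Sigma(d\xi)\le C$. Therefore
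\[
\xi^{-1}\Sigma([0,\xi])\le\int_{(0,\xi]}\zeta^{-1}\,\Sigma(d\zeta)\longrightarrow0\qquad\text{as }\xi\downarrow0 .\qedhere
\]
\end{proof}

\section{Examples of Hamiltonians satisfying the hypotheses}\label{sec:examples}

Let $v_x$ be i.i.d.\ random variables with a bounded density, and let $W>0$ and $\mu\in\rr$. After dividing by a constant, each Hamiltonian below satisfies assumptions (1)--(3) as soon as $W$ exceeds a fixed multiple of the other couplings. The multiple depends on the bound for the density, but not on $\mu$.

\smallskip
\noindent\textbf{Spinless fermions.} With $\nu=s=1$, take
\[
H=\sum_x\Big(-t\,(c_x^*c_{x+1}+c_{x+1}^*c_x)+U\,n_xn_{x+1}+(Wv_x-\mu)\,n_x\Big).
\]
For either sign of $U$, and with no condition on $U/t$, the correlation $\omega(c_x^*c_y)$ decays exponentially. This is the random counterpart of the quasi-periodic model in \cite{Ma}. Further hopping terms and interactions of finite range may be added.

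\smallskip
\noindent\textbf{Spin chains in a random field.} With $\nu=1$ and spin $S=s/2$, take
\[
H=\sum_x\Big(J\,(S^1_xS^1_{x+1}+S^2_xS^2_{x+1})+J'S^3_xS^3_{x+1}+(Wv_x-\mu)\,S^3_x\Big).
\]
This includes the Heisenberg chain $J=J'$. The transverse correlation $\omega(S_x^+S_y^-)$ decays exponentially. By Theorem \ref{thm:flux}, the ground state energy is exponentially insensitive to a twist of the boundary condition.

\smallskip
\noindent\textbf{Anderson--Hubbard chains and ladders.} With $s=2$, take
\[
H=-t\sum_{x,\sigma}(c^*_{x,\sigma}c_{x+1,\sigma}+c^*_{x+1,\sigma}c_{x,\sigma})+U\sum_xn_{x,\uparrow}n_{x,\downarrow}+\sum_x(Wv_x-\mu)\,n_x ,
\]
or the same model on a ladder with $\nu$ legs. The one-particle and pair correlations decay exponentially, for repulsive as well as attractive $U$.

The last model shows why Theorem \ref{thm:corr} is restricted to charged observables. Take $t=0$ and $U>0$, and suppose that $-U<Wv_x-\mu<0$ with positive probability. Sites with this property are singly occupied in all ground states, and their spins are free. Any two of them can form a singlet, however far apart they are. So, under our assumptions, there can be ground states whose spin correlations do not decay at all.

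\section{Appendix}

\subsection{Averaging over the potential}

The following estimate plays the role of the Wegner estimate. It uses only the concavity of the ground state energy, as in \cite{AWe,AGL}.

\begin{lemma}\label{lem:wegner}
Let $H=H'+\sum_ih_{x,i}n_{x,i}$, where $H'$ is independent of $h_{x,1},\dots,h_{x,\nu}$. If $\lambda\ge1$, then $\ee\,\osc_x(H,\delta)\le3p\sqrt\delta$ for all $\delta\ge0$.
\end{lemma}

\begin{proof}
By monotonicity in $\delta$, we may assume $\delta>0$. Fix $i$, condition on everything except $h=h_{x,i}$, and write $n=n_{x,i}$. The ground state energy $E(h)$ is concave, with slopes in $[0,s]$. If $\omega(\Hh)\le\delta$, the variational principle gives
\[
E(h\pm t)\le E(h)+\delta\pm t\,\omega(n)\qquad\text{for }t>0 .
\]
So for two such states,
\[
|\omega(n)-\omega'(n)|\le\frac{2E(h)-E(h+t)-E(h-t)}{t}+\frac{2\delta}t .
\]
The numerator of the first fraction is non-negative. Its integral over $h\in\rr$ is $t^2$ times the total variation of $E'$, and so it is at most $st^2$. The mean of the right side is therefore at most $st/\lambda+2\delta/t$. Take $t=\sqrt\delta$, sum over $i$, and use $\nu(s+2)\le3p$.
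\end{proof}

\subsection{The IMS formula and an Agmon bound}\label{sec:agmon}

Let $H$ be an extension of $H_I$, with the normalization \eqref{eq:vac}. Write $\Phi_b=\sum_{|k|\le p}\Phi_b^k$, where $\Phi_b^k$ raises $n_b$ by $k$ and lowers $n_{b+1}$ by $k$. These operators are Fourier coefficients of $t\mapsto e^{itn_b}\Phi_be^{-itn_b}$, so $\norm{\Phi_b^k}\le2$. The operator $\Phi_b^k$ changes the profile $q$ into $q^{b,k}$. For a real function $f$ of the profile, put
\[
\nabla_{b,k}f(q)=f(q^{b,k})-f(q),\qquad|\nabla f|^2=\sum_{b\in\mathcal B(I)}\sum_{|k|\le p}(\nabla_{b,k}f)^2 .
\]

\begin{lemma}\label{lem:ims}
If the real invariant functions $f_j$ satisfy $\sum_jf_j^2=1$, then
\[
\sum_jf_j\Hh f_j\le\Hh+\sum_j|\nabla f_j|^2 .
\]
\end{lemma}

\begin{proof}
We have $\sum_jf_j\Hh f_j=\Hh-\frac12\sum_j[f_j,[f_j,H]]$. An invariant $f$ commutes with the potential and with $K$, and $[f,\Phi_b^k]=\Phi_b^k\nabla_{b,k}f$. With $g_{b,k}=|\nabla_{b,k}f|$ we have $\Phi_b^kg_{b,k}=g_{b,-k}\Phi_b^k$. So
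\[
[f,[f,H]]=\sum_{b,k}g_{b,-k}\,\Phi_b^k\,g_{b,k}.
\]
The expectation of this operator in a vector $v$ is at most $2\sum_{b,k}\norm{g_{b,-k}v}\norm{g_{b,k}v}\le2\langle v,|\nabla f|^2v\rangle$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:agmon}
Let $u,V\ge0$ be invariant functions with $|\nabla_{b,k}u|\le|k|$ and $\Piv(u)\le V$. Put $\Pi=\ind{u>0}$, and suppose that $\Pi V\Pi\le a\,\Pi\Hh\Pi$ for some $0<a\le4$. Then, for $0<\kappa\le\kappa_0=(640p^3)^{-1/2}$ and $R\ge1/\kappa$,
\[
V\,\ind{u\ge R}\le a\Big(1+\frac{\kappa^2}{\kappa_0^2}\Big)\Hh+4\norm V e^{-2\kappa R}.
\]
\end{lemma}

\begin{proof}
Define
\[
\alpha(t)=\frac\pi2\cdot\frac{e^{\kappa\min(t,R)}-1}{e^{\kappa R}-1}\qquad(t\ge0),
\]
and write $\alpha$ also for the invariant function $\alpha(u)$. Since $\sin\alpha=\Pi\sin\alpha$, the hypothesis and Lemma \ref{lem:ims}, applied to the pair $\sin\alpha,\cos\alpha$, give
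\begin{equation}\label{eq:ag1}
V\sin^2\alpha\le a\,\sin\alpha\;\Hh\,\sin\alpha\le a\Hh+a|\nabla\alpha|^2 .
\end{equation}
We have $\kappa p\le1$, $\kappa R\ge1$ and $\alpha\le\frac\pi2\sin\alpha$. So for $|t-u|\le p$,
\[
0\le\alpha'(t)\le e\kappa\Big(\alpha(u)+\frac{\pi/2}{e^{\kappa R}-1}\Big)\le\frac{e\pi}2\,\kappa\,\big(\sin\alpha(u)+2e^{-\kappa R}\big).
\]
Moreover $|\nabla u|^2\le2p^3\Piv(u)\le2p^3V$. Hence
\[
a|\nabla\alpha|^2\le80\,a\,p^3\kappa^2\,V\big(\sin^2\alpha+4e^{-2\kappa R}\big)\le\gamma\,V\big(\sin^2\alpha+4e^{-2\kappa R}\big),\qquad\gamma=\frac{\kappa^2}{2\kappa_0^2}\le\frac12 .
\]
Inserting this in \eqref{eq:ag1} yields
\[
(1-\gamma)\,V\sin^2\alpha\le a\Hh+2\norm Ve^{-2\kappa R}.
\]
The lemma follows, since $(1-\gamma)^{-1}\le1+2\gamma\le2$, and $\sin\alpha=1$ where $u\ge R$.
\end{proof}

\end{document}
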